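\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\Q}{\mathsf Q}
\newcommand{\te}{\tilde e}
\newcommand{\sv}{\mathsf v}
\newcommand{\se}{\mathsf e}
\newcommand{\w}{\omega}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Universality in a noisy anharmonic lattice field]
{Even anharmonicity in a noisy Hamiltonian lattice field:
universality up to the logarithmic scale}
\author{Claude}
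\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bernardin--Stoltz chain with exchange noise, at zero tension,
with potential $u^2/2+\gamma V(u)$, where $V$ is even and convex. For quartic
$V$ and $\gamma_n=n^{-b}$, Bernardin, Gon\c calves, Jara and Simon obtained the
harmonic scaling limits on the space scale $n$: a $\frac32$-L\'evy limit for
the energy if $b>\frac14$, and a diffusive limit for the volume if
$b>\frac12$. We prove both limits under the single condition
$\gamma_n^2\log n\to0$. For a fixed anharmonicity of any size, we prove that
energy and volume evolve on the time scales $n^{3/2}$ and $n^2$, and that the
Green--Kubo integral with Laplace parameter $z$ diverges like $z^{-1/2}$, all
up to logarithmic factors.
\end{abstract}

\maketitle

\section{Introduction}

Energy transport in one dimensional systems with several conserved quantities
is usually anomalous. Nonlinear fluctuating hydrodynamics \cite{vB,S,SS}
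predicts the form of the anomaly from the equilibrium averages of the
currents. For a chain with an even potential at zero tension, the prediction
is a diffusive sound mode and a heat mode that spreads like a
$\frac32$-stable L\'evy process. This has been proved for harmonic chains with
a conservative noise \cite{BGJ,JKO}, in which correlations of a given order
satisfy closed equations.

Much less is known for nonlinear interactions. The closest work to ours is
that of Bernardin, Gon\c calves, Jara and Simon \cite{BGJS}, who added a
quartic potential of strength $\gamma_n=cn^{-b}$ to the model of \cite{BS,BGJ}.
They obtained the harmonic limit of the energy correlations for $b>\frac14$
and of the volume correlations for $b>\frac12$, and conjectured that these
restrictions can be removed. Gon\c calves and Hayashi \cite{GH} and Hayashi
and Olla \cite{HO} later derived L\'evy and stochastic Burgers limits for more
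general potentials, again with anharmonic terms that vanish with the scaling
parameter. For a fixed nonlinearity, Bernardin and Gon\c calves \cite{BG}
treated the exponential potential, which is not even. They showed that the
fluctuations do not evolve on time scales $n^a$ with $a<\frac43$, and bounded
the Green--Kubo integral from below by $z^{-1/4}$.

Here we prove the two harmonic limits whenever $\gamma_n^2\log n\to0$, hence
for every $b>0$, and for a general even convex perturbation. The estimates do
not require $\gamma$ to be small. At fixed $\gamma$ they identify the dynamical
exponents $\frac32$ and $2$ and the Green--Kubo exponent $\frac12$. To our
knowledge these exponents had not been established for a fixed anharmonic
potential. We do not obtain a scaling limit at fixed $\gamma$, where
logarithmic corrections are expected (Remark \ref{rem:log}).

The main obstacle is that the sound velocity depends on the local energy. The
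volume current therefore contains a product of volume and energy fluctuations,
and the noise alone does not average this product fast enough. We remove it by
measuring distances along characteristics: a site counts for a length
$1+\alpha\te_x$, where $\te_x$ is its centered energy and $\alpha$ is a
thermodynamic constant. After this change the remaining current is of third
order, and costs only a logarithm.

Several ingredients have earlier sources. The quadratic corrector for the
energy comes from \cite{BGJ}, and straightening characteristics is a classical
device for hyperbolic equations. Lemma \ref{lem:local} is an algebraic form of
the second order Boltzmann--Gibbs principle \cite{GJ,GJS}. It extends the
identity used for $\w_x^3$ in \cite[Section 5.2]{BGJS} to all local functions.
Estimates of $\mathcal H_{-1}$ norms by degree, and variational bounds on
Green--Kubo integrals, follow \cite{LQSY,BG}. For the use of flows in
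replacement estimates see \cite{JM}.

Section \ref{sec:model} defines the model and Section \ref{sec:results} states
the results. The general estimates are in Section \ref{sec:tools}. They are
applied to the volume in Section \ref{sec:vol} and to the energy in Section
\ref{sec:en}. Two appendices contain the periodic approximation of the dynamics
and a computation with the generator.

\medskip
\noindent\textbf{Notations.} We write $a\lesssim b$ or $a=O(b)$ if
$|a|\le Cb$, with $C$ depending only on the potential $V$ and on the number
$\gamma_0$ fixed below. The shift is $(\tau_x\w)_y=\w_{x+y}$, and
$\tau_xF=F\circ\tau_x$. For a function $\phi$ of one variable, $\phi_x$ means
$\phi(\w_x)$.

\section{Model and notations}\label{sec:model}

\subsection{The dynamics}

Let $V$ be smooth, even and convex, with $V(0)=0$ and with all derivatives of
polynomial growth. The case of \cite{BGJS} is $V(u)=u^4/4$. Fix an arbitrary
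$\gamma_0>0$. For $\gamma\in(0,\gamma_0]$ put
\[
e(u)=\tfrac12u^2+\gamma V(u),\qquad \xi=e'.
\]
The generator on $\R^\Z$ is $\cL=\cA+\cS$, where
\[
\cA=\sum_x(\xi_{x+1}-\xi_{x-1})\partial_{\w_x},\qquad
\cS=\sum_b\nabla_b,\qquad \nabla_bF(\w)=F(\w^{b,b+1})-F(\w),
\]
and $\w^{b,b+1}$ is $\w$ with the values at $b$ and $b+1$ exchanged. The
process is the limit of its periodic versions (Appendix \ref{app:ring}). The
product measures $\nu_{\beta,\tau}$ with marginals proportional to
$\exp\{-\beta(e(u)+\tau u)\}du$ are invariant.

We start the process from $\nu=\nu_{1,0}$. Other temperatures reduce to this
one by rescaling $\w$, which preserves our class of potentials. We write
$\langle\cdot\rangle$ for the average under $\nu$, $\|\cdot\|$ for the norm of
$L^2(\nu)$, and
\[
\te_x=e_x-\langle e_0\rangle,\qquad \sigma^2=\langle\te_0^2\rangle,\qquad
\chi=\langle\w_0^2\rangle,\qquad \rho=1/\chi .
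\]
The constants $\sigma^2$ and $\chi$ are bounded above and away from zero.
Since $\langle\w_0\xi_0\rangle=1$, we have $1\le\rho\le1+O(\gamma)$. Moreover
$\sigma^2\to\frac12$ as $\gamma\to0$. The sound velocity is $-2\rho$.

\subsection{Correlation fields}

Let $\gamma=\gamma_n\in(0,\gamma_0]$ and let $T_n$ be a time scale. For
$f,g\in C_c^\infty(\R)$ define
\begin{align*}
\mathbf V^n_t&=\frac1n\sum_{x,y}f\Big(\frac{x+2\rho\,tT_n}n\Big)
 g\Big(\frac yn\Big)\,\E\big[\w_x(tT_n)\,\w_y(0)\big],\\
\mathbf E^n_t&=\frac1n\sum_{x,y}f\Big(\frac xn\Big)g\Big(\frac yn\Big)\,
 \E\big[\te_x(tT_n)\,\te_y(0)\big].
\end{align*}
These are the correlation fields of \cite{BGJS}, with the volume observed in
the frame of the exact sound velocity. We also use
\[
C^v(p,t)=\sum_xe^{ipx}\,\E[\w_x(t)\w_0(0)],\qquad
C^e(p,t)=\sum_xe^{ipx}\,\E[\te_x(t)\te_0(0)].
\]
The Hamiltonian energy current is $j_x=-\xi_x\xi_{x+1}$, and its Green--Kubo
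integral is
\[
\kappa(z)=\int_0^\infty e^{-zt}\sum_x\E[j_x(t)j_0(0)]\,dt,\qquad z>0.
\]
All these sums converge absolutely, by Appendix \ref{app:ring}.

\section{Statement of the main results}\label{sec:results}

\subsection{Macroscopic fluctuations}

Let $(\gamma_n)$ be any sequence in $(0,\gamma_0]$, possibly constant, and set
\[
\Gamma_n=1+\gamma_n^2\log n .
\]
Fix $f,g\in C_c^\infty(\R)$ and $t,T>0$.

\begin{theo}[Volume fluctuations]\label{th:vol}\leavevmode
\begin{enumerate}[1.]
\item If $T_n=o(n^2/\Gamma_n)$, then $\mathbf V^n_t-\mathbf V^n_0\to0$.
\item If $T_n=n^2$ and $\gamma_n^2\log n\to0$, then
$\mathbf V^n_t\to\int_\R g\,e^{t\Delta}f\,du$.
\item If $T_n/n^2\to\infty$, then $\int_0^T|\mathbf V^n_s|^2ds\to0$.
\end{enumerate}
\end{theo}

\begin{theo}[Energy fluctuations]\label{th:en}\leavevmode
\begin{enumerate}[1.]
\item If $T_n=o(n^{3/2}/\Gamma_n)$, then $\mathbf E^n_t-\mathbf E^n_0\to0$.
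\item If $T_n=n^{3/2}$ and $\gamma_n^2\log n\to0$, then\footnote{The factor
$\frac12$ is the limiting variance of $e_0$. The factor $2$ displayed in
\cite{BGJS} is the variance of $\w_0^2$.}
\[
\mathbf E^n_t\to\frac12\int_\R g\,e^{t\mathbf L}f\,du,\qquad
\mathbf L=-\tfrac1{\sqrt2}\big((-\Delta)^{3/4}-\nabla(-\Delta)^{1/4}\big).
\]
\item If $T_n/(n^{3/2}\Gamma_n)\to\infty$, then
$\int_0^T|\mathbf E^n_s|^2ds\to0$.
\end{enumerate}
\end{theo}

Thus, for any fixed $\gamma$, the energy field is frozen at times much shorter
than $n^{3/2}/\log n$ and decorrelated at times much longer than
$n^{3/2}\log n$.

\begin{theo}[Green--Kubo integral]\label{th:gk}
There is $z_0>0$ such that, for $\gamma\in(0,\gamma_0]$ and $0<z\le z_0$,
\[
\frac{z^{-1/2}}{\sqrt{1+\gamma^2\log(1/z)}}\lesssim\kappa(z)\lesssim z^{-1/2}.
\]
\end{theo}

\begin{rem}
For the quartic potential, \cite{BGJS} uses a frame of velocity
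$-2-6\chi\gamma$. Gaussian moments give $\chi=1-3\gamma+O(\gamma^2)$ and
$\rho=1+3\gamma-15\gamma^2+O(\gamma^3)$, so the exact velocity exceeds that one
by $12\gamma^2+O(\gamma^3)$. For $0<b<\frac12$, Theorem \ref{th:vol} then shows
that in the frame of \cite{BGJS} the field drifts at times of order
$n^{1+2b}$. This is where the result of that paper stops. The absence of
evolution for all $T_n=n^a$ with $a<2$, conjectured in \cite[Remark 3.1]{BGJS},
holds for every $b\ge0$ in the exact frame.
\end{rem}

\begin{rem}\label{rem:log}
Mode coupling arguments suggest that the cubic term of the sound current
produces logarithmic corrections \cite{vB,S}. Its second order contribution to
the diffusivity is of size $\gamma^2\log n$. We therefore expect the condition
$\gamma_n^2\log n\to0$ to be optimal. This is not proved here.
\end{rem}

\subsection{Estimates for a single Fourier mode}

Theorems \ref{th:vol} and \ref{th:en} follow from a quantitative statement. Put
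\[
\Theta_v(p)=2i\rho p+p^2,\qquad
\Theta_e(p)=\frac{(\rho|p|)^{3/2}}{2\sqrt2\,\sigma^2}(1-i\operatorname{sgn}p),
\qquad l_p=\log\frac1{|p|}.
\]

\begin{theo}\label{th:mode}
There is $p_0>0$ such that, for $\gamma\in(0,\gamma_0]$, $0<|p|\le p_0$,
$t\ge0$ and $T>0$,
\begin{align}
|C^v(p,t)-\chi e^{-t\Theta_v(p)}|
 &\lesssim\gamma\sqrt{l_p}\,\min\{1,|p|\sqrt{1+t}\}+|p|,\label{v1}\\
\int_0^\infty|C^v(p,s)|^2ds&\lesssim p^{-2},\label{v2}\\
|C^e(p,t)-\sigma^2e^{-t\Theta_e(p)}|
 &\lesssim\gamma\sqrt{l_p}\,\min\{1,|p|^{3/4}\sqrt t\}+|p|^{1/8},\label{e1}\\
\frac1T\int_0^T|C^e(p,s)|^2ds
 &\lesssim\frac{1+\gamma^2l_p}{T|p|^{3/2}}+|p|^{1/4}l_p.\label{e2}
\end{align}
\end{theo}

\begin{proof}[Proof of Theorems \ref{th:vol} and \ref{th:en}]
Let $\hat f_n(k)=n^{-1}\sum_xf(x/n)e^{-ikx/n}$. Then
\[
\mathbf E^n_t=\frac1{2\pi}\int_{-\pi n}^{\pi n}
\hat f_n(k)\hat g_n(-k)\,C^e(k/n,tT_n)\,dk .
\]
The same formula holds for $\mathbf V^n_t$, with $C^v$ in place of $C^e$ and
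with $f$ replaced by $f(\cdot+y)$, $y=2\rho tT_n/n$. The discrete transform of
$f(\cdot+y)$ is $e^{iky}(\hat f(k)+o(1))$, uniformly in $y$, and this phase
cancels the imaginary part of $\Theta_v$. On $|k|\le\pi n$ all the transforms
are bounded by $C(f,g)(1+k^2)^{-1}$, and $|C^v|,|C^e|\lesssim1$. Items 1 and 2
follow from \eqref{v1}, \eqref{e1} and dominated convergence, because the
symbol of $\mathbf L$ is $-2^{-1/2}|k|^{3/2}(1-i\operatorname{sgn}k)$. Item 3
follows in the same way from \eqref{v2}, \eqref{e2} and Minkowski's inequality.
\end{proof}

\section{Estimate tools}\label{sec:tools}

\subsection{Approximate eigenfunctions}

Fix $p\in\R$ and $\lambda\in(0,\frac12]$. For a complex local function
$F\in L^2(\nu)$, with conjugate $F^*$, define the seminorms
\[
\|F\|_p^2=\sum_xe^{ipx}\operatorname{Cov}(\tau_xF,F^*),\qquad
\|F\|_*=\inf_H\big\{\lambda^{-1/2}\|F-\nabla_0H\|_p+\|H\|\big\},
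\]
where $H$ ranges over local functions. The second one plays the role of an
$\mathcal H_{-1,\lambda}$ norm. Write $F\equiv G$ if $\|F-G\|_p=0$. Constants
are equivalent to $0$, and
\begin{equation}\label{basic}
\tau_1F\equiv e^{-ip}F,\qquad \|F\|_*\le\lambda^{-1/2}\|F\|_p,\qquad
\Big\|\sum_b\nabla_bH_b\Big\|_*\le\Big\|\sum_be^{-ipb}\tau_{-b}H_b\Big\|.
\end{equation}

We call \emph{regular} a series $\sum_{r\ge1}F_r$ of smooth local functions
such that $F_r$ depends on the sites $|x|\le C+r$ and $\|F_r\|+\|\cL F_r\|$
decays exponentially in $r$. We apply $\cL$ to such a series term by term.
Both series converge for both seminorms.

\begin{lem}\label{lem:eig}
Let $(X,C)$ be $(\w_0,C^v)$ or $(\te_0,C^e)$. Suppose that $U$ is regular,
$\re\Theta>0$, and
\[
\|U-X\|_p\le\epsilon,\qquad\|\cL U+\Theta U\|_*\le\eta .
\]
Then, with $\theta=\min\{t,1/\re\Theta\}$,
\begin{align*}
|C(p,t)-\langle X^2\rangle e^{-t\Theta}|
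 &\lesssim\epsilon+\eta(\sqrt\theta+\sqrt\lambda\,\theta),\\
\frac1T\int_0^T|C(p,s)|^2ds
 &\lesssim\epsilon^2+\frac1{T\re\Theta}
 +\frac{\eta^2(\lambda+1/T)}{(\re\Theta)^2}.
\end{align*}
\end{lem}

\begin{proof}
By taking partial sums we may assume that $U$ is local. Work on a ring of $N$
sites, with $p_N\in2\pi\Z/N$ and $p_N\to p$. There $\cA$ generates the unitary
group of a measure preserving flow, and $\cS$ is bounded and self-adjoint. Let
$P_t$ be the semigroup of $\cL$, let $(\cdot,\cdot)$ be the scalar product, and
put
\[
\cD(v)=(v,-\cS v)=\tfrac12\sum_b\|\nabla_bv\|^2,\qquad
[F]=N^{-1/2}\sum_xe^{ip_Nx}(\tau_xF-\langle F\rangle).
\]
For local $F$ we have $\|[F]\|\to\|F\|_p$. Since $\nabla_b$ is self-adjoint,
the Cauchy--Schwarz inequality gives
$|([\nabla_0H],v)|\le\|H\|\sqrt{2\cD(v)}$. Hence, uniformly in $v$,
\begin{equation}\label{dual}
|([F],v)|\le(\|F\|_*+o(1))\big(\sqrt\lambda\|v\|+\sqrt{2\cD(v)}\big),
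\qquad N\to\infty.
\end{equation}
Let $v_t=P_t^*[X]$. From $\frac d{dt}\|v_t\|^2=-2\cD(v_t)$ we get
\begin{equation}\label{diss}
\|v_t\|^2\le\langle X^2\rangle,\qquad
2\int_0^\infty\cD(v_t)\,dt\le\langle X^2\rangle.
\end{equation}
The function $a(t)=([U],v_t)$ differs from $([X],v_t)$ by
$O(\epsilon)+o(1)$, and $([X],v_t)\to C(p,t)$ by Appendix \ref{app:ring}.
Moreover
\[
a(t)=e^{-t\Theta}a(0)+\int_0^te^{-(t-s)\Theta}\big([\cL U+\Theta U],v_s\big)\,ds .
\]
Insert \eqref{dual} and \eqref{diss}. The Cauchy--Schwarz inequality gives the
first bound, and Young's convolution inequality gives the second.
\end{proof}

\subsection{Degree, parity and $\mathcal H_{-1}$ bounds}

The functions used below depend on $\gamma$, on $p$ and on a small complex
parameter $\mu$. We set
\[
m=|\mu|,\qquad\delta=\gamma+m .
\]
A smooth function $\phi$ of one variable is \emph{admissible} if, for each
$k\ge0$ and $\epsilon>0$, the bound
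$|\phi^{(k)}(u)|\le C(k,\epsilon)\exp(\epsilon e(u))$ holds uniformly in the
parameters once $m$ is small enough. Let $\cK$ be the class of sums of a
bounded number of products of admissible functions of the variables $\w_x$,
with $|x|$ bounded. It is stable under products, bounded shifts, $\nabla_b$ and
$\cL$. A term written $\epsilon\cK$ in a formula is $\epsilon$ times an element
of $\cK$, and similarly for other classes. Only finitely many such operations
are performed, so all the constants below are uniform for $m$ small.

Every $F\in\cK$ is a constant plus a bounded number of products of centered
admissible factors, at distinct sites, each factor being even or odd. The
number of factors is the \emph{degree} of the product. We say that $F$ has
degree at least $d$ if only such products of degree at least $d$ occur. We call
$F$ \emph{odd} if $F(-\w)=-F(\w)$. Then each product may be taken with an odd
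number of odd factors. An element of $\cK$ is \emph{residual} if it is a sum of
products of degree at least $3$ and of terms $\nabla_bH$ with $H\in\cK$.

For a finite $I\subset\Z$, consider the functions that are odd in $\w_x$ for
each $x\in I$ and even in each of the other variables. These spaces give an
orthogonal decomposition of $L^2(\nu)$. The sets $I$ on which a function has a
nonzero component are its \emph{parity sets}. Distant translates are orthogonal
in the following situation:
\begin{equation}\label{orth}
\begin{gathered}
\text{if the parity sets of $X$ are nonempty and have their minima}\\
\text{in a fixed bounded interval, then }\|X\|_p\lesssim\|X\|.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:flow}
Let $F\in\cK$ depend on sites $x\le0$, and let $B$ depend on finitely many
sites $x\ge1$. Assume either that $B=1$, or that $F$ is odd and the parity sets
of $B$ have bounded cardinality. Then
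\[
\|FB\|_*^2\lesssim\|B\|^2\times
\begin{cases}
1&\text{if $F=\nabla_bH$ with $b\le-1$, $H\in\cK$ depending on sites $x\le0$},\\
\lambda^{-1/2}&\text{if $F$ has degree at least $2$},\\
\log(1/\lambda)&\text{if $F$ has degree at least $3$}.
\end{cases}
\]
The same holds with left and right interchanged.
\end{lem}

\begin{proof}
The first case follows from $FB=\nabla_b(HB)$ and \eqref{basic}. In the other
two we may assume that $F$ is a single product of degree $d$, and that all
parity sets of $B$ have the same cardinality $k$. By the first case we may also
rearrange the factors with a bounded number of exchanges. We put them on the
sites $-d+1,\dots,0$, with an odd factor at $0$ when $F$ is odd.

Call \emph{anchored} any linear combination $F'$ of products obtained by
keeping the factor at $0$ and placing the others at distinct negative sites.
The translates $\tau_x(F'B)$ are pairwise orthogonal. Indeed, if $B=1$, then
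$x$ is the rightmost site carrying a centered factor. Otherwise $x$ is the
$(k+1)$-th largest element of every parity set of $\tau_x(F'B)$. So if
$F=F'+\sum_{b\le-2}\nabla_bH_b$ with $F'$ and $H_b$ anchored, \eqref{basic}
yields
\begin{equation}\label{flow}
\|FB\|_*^2\lesssim\|B\|^2\Big(\lambda^{-1}\|F'\|^2+\sum_b\|H_b\|^2\Big).
\end{equation}
Let $h=\lceil\lambda^{-1/2}\rceil$.

For $d\ge2$, let $F_s$ be $F$ with its leftmost factor moved $s$ steps to the
left. The $F_s$ are orthogonal, and consecutive ones differ by one exchange.
Take $F'=h^{-1}\sum_{0\le s<h}F_s$ and telescope. This gives
$\|F'\|^2\lesssim1/h$ and $\sum_b\|H_b\|^2\lesssim h$.

For $d\ge3$ and $0\le s\le s'$, let $F_{s,s'}$ be $F$ with its leftmost factor
moved $s'$ steps, and the next one $s$ steps, to the left. These functions are
orthogonal, and neighbors in the wedge $\{0\le s\le s'\}$ differ by one
exchange. Choose $(s,s')$ uniformly in $[h,2h)\times[3h,4h)$. Join it to the
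origin by a monotone lattice path in the wedge that stays at bounded distance
from the straight segment. An edge at distance $r$ from the origin is used with
probability $O(1/(1+r))$. Let $F'$ be the average of $F_{s,s'}$, telescope along
the path, and average. Distinct edges that use the same bond $b$ start from
distinct, hence orthogonal, products. Therefore
\[
\|F'\|^2\lesssim h^{-2},\qquad
\sum_b\|H_b\|^2\lesssim\sum_{r\le6h}\frac{1+r}{(1+r)^2}\lesssim\log(1/\lambda).
\]
In both cases \eqref{flow} gives the claim. The last assertion follows by
reflection.
\end{proof}

In particular, $\|Z\|_*^2\lesssim\log(1/\lambda)$ for every residual $Z$.

\subsection{Decomposition of local functions}

Near $(\beta,\tau)=(1,0)$ the Gibbs measures are parametrized by the averages
$\sv$ of $\w_0$ and $\se$ of $\te_0$. Let $\overline F(\sv,\se)$ be the average
of $F$ under the corresponding measure. We write $O_3$ for a function that
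vanishes at $(0,0)$ together with its derivatives of order one and two. We call
$F$ \emph{flat} if $\overline F=O_3$. Residual functions are flat, and
\begin{equation}\label{zero}
\overline{\cL F}=\overline{\nabla_bF}=\overline{\tau_1F-F}=0 .
\end{equation}

\begin{lem}\label{lem:local}
Every $F\in\cK$ can be written as
\[
F=a_0+a_1\w_0+a_2\te_0+a_3\w_0\w_1+a_4\w_0\te_1+a_5\te_0\te_1+\cL G+Z,
\]
with $G\in\cK$, $Z$ residual, and bounded coefficients determined by
\[
\overline F=a_0+a_1\sv+a_2\se+a_3\sv^2+a_4\sv\se+a_5\se^2+O_3 .
\]
If $F$ is odd and flat, then $F=\cL G+Z$ with $G$ and $Z$ odd.
\end{lem}

\begin{proof}
A bounded permutation of the sites changes an element of $\cK$ by a residual
function. Also $\cS G$ is residual, so we may use $\cA$ in place of $\cL$.

Let $\phi$ be admissible and orthogonal to $1$, $u$ and $e(u)$ for the one-site
marginal of $\nu$. Put
\[
f(u)=\exp(e(u))\int_u^\infty\phi(s)\exp(-e(s))\,ds,\qquad\text{so that}\qquad
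\xi f-f'=\phi .
\]
For $u,s\ge0$ we have $e(u+s)-e(u)\ge s^2/2$, which gives the admissibility
bound for $f$ on $\R_+$. On $\R_-$ it is obtained in the same way, because
$\phi$ is centered and the integral can be taken from $-\infty$. The
differential equation then bounds the derivatives, so $f$ is admissible.
Integration by parts gives
\[
\langle f_0\rangle=\langle\phi_0\w_0\rangle=0,\qquad
\langle f'_0\rangle=\langle f_0\xi_0\rangle=\langle\phi_0e_0\rangle=0 .
\]
Computing $\cA(f_0\w_1)$, we find
\begin{equation}\label{one}
\phi_0=X-\cA(f_0\w_1),\qquad
X=f_0'(\xi_1\w_1-1)-\xi_{-1}f'_0\w_1+f_0\xi_2 ,
\end{equation}
and $X$ has degree at least $2$. If $\varphi$ is admissible and centered, then
\begin{equation}\label{two}
\phi_0\varphi_4=X\varphi_4+f_0\w_1\varphi_4'(\xi_5-\xi_3)-\cA(f_0\w_1\varphi_4),
\end{equation}
and the first two terms on the right have degree at least $3$.

Now split each centered factor in $F$ into a combination of $u$ and $\te$ and a
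function $\phi$ as above. Apply \eqref{one} to the products of degree one.
Then apply \eqref{two}, after a permutation, to every product of degree two
that contains a factor of type $\phi$. This gives the decomposition. The
coefficients are identified by \eqref{zero}. For the last statement take odd
parts: $\cL$ and $\nabla_b$ commute with $\w\mapsto-\w$.
\end{proof}

\subsection{The characteristic length of a site}

Integration by parts under $\nu_{\beta,\tau}$ gives
\begin{equation}\label{ibp}
\overline{\xi_0}=-\tau,\qquad
\overline{\w_0\xi_0}=\overline{\xi_0}\,\sv+\beta^{-1},\qquad
\overline{\te_0\xi_0}=\overline{\xi_0}\,(\se+\beta^{-1}).
\end{equation}
The function $\overline{\xi_0}$ is odd in $\sv$. Its derivative in $\sv$ at
$\sv=0$ is
\[
\frac1{\beta\,\overline{\w_0^2}}
=1+\gamma\,\frac{\overline{\w_0V'(\w_0)}}{\overline{\w_0^2}} .
\]
Hence there is a real number $\alpha=O(\gamma)$ such that
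\begin{equation}\label{alpha}
\overline{\xi_0}=\rho\,\sv\,(1-\alpha\se)+O_3 .
\end{equation}
Define
\[
\ell_x=1+\alpha\te_x,\qquad\psi_x=\exp(-\mu\ell_x).
\]
Each $\psi_x$ is even, and $\psi_x^{\pm1}\in1+m\cK$. The following odd functions
will appear when $\cL$ acts at an end of a product of $\psi$'s:
\begin{equation}\label{Lambda}
\begin{split}
\Lambda^-&=(\psi_0-\psi_1^{-1})\xi_0+\mu\alpha\,\w_0\xi_0\xi_1
 +(\psi_{-1}+\psi_1^{-1}-2)\w_0,\\
\Lambda^+&=(\psi_{-1}^{-1}-\psi_0)\xi_0-\mu\alpha\,\w_0\xi_0\xi_{-1}
 +(\psi_1+\psi_{-1}^{-1}-2)\w_0 .
\end{split}
\end{equation}

\begin{lem}\label{lem:end}
There are odd $G^\pm\in\cK$ and odd residual $Z^\pm$ such that
\[
\Lambda^\pm=(\pm2\rho\mu+\mu^2)\w_0+\mu\gamma(\cL G^\pm+Z^\pm)+m^2\delta\,\cK .
\]
\end{lem}

\begin{proof}
Expand in $\mu$, with a remainder in $m^3\cK$. The coefficient of $\mu^2$ lies
in $\w_0+\gamma\cK$. The coefficient of $\mu$ in $\Lambda^\pm$ is
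\[
\pm w^\pm+\alpha(\te_{\mp1}-\te_{\pm1})\w_0,\qquad
w^\pm=\xi_0(\ell_0+\ell_{\mp1})-\alpha\,\w_0\xi_0\xi_{\mp1}.
\]
It lies in $\pm2\rho\w_0+\gamma\cK$. The term with $\te_{\mp1}-\te_{\pm1}$ has
zero average under every Gibbs measure. By \eqref{ibp} and \eqref{alpha},
\[
\overline{w^\pm}=2\,\overline{\xi_0}\,(1+\alpha\se)
-\alpha\,\overline{\xi_0}^{\,2}\sv=2\rho\sv+O_3 .
\]
The coefficient of $\mu$ is therefore $\pm2\rho\w_0+\gamma W^\pm$, with
$W^\pm\in\cK$ odd and flat. Apply Lemma \ref{lem:local} to $W^\pm$.
\end{proof}

The cancellation of the term $\sv\se$ in $\overline{w^\pm}$ is the reason for
introducing $\ell_x$.

\section{Proof of the estimates for the volume field}\label{sec:vol}

\subsection{The corrected volume mode}

Let $\mu=ip$, let $M$ be an integer with $2\le M\le3p^{-2}$, and let
$\lambda=1/M$. Set
\[
\Phi=\exp\Big(-\mu\alpha\sum_{x=1}^{M}\big(1-\tfrac xM\big)\te_x\Big).
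\]
This function has modulus one and is even in each variable. Write $X\simeq Y$
if $\|X-Y\|_p\lesssim\gamma|p|M^{-1/2}$. Note that
$\gamma p^2\lesssim\gamma|p|M^{-1/2}$.

\begin{lem}\label{lem:phi}
For odd $F\in\cK$,
\begin{gather}
(\tau_1F)\Phi\simeq\psi_0F\Phi,\qquad
(\tau_{-1}F)\Phi\simeq\psi_1^{-1}F\Phi,\label{sh}\\
\cL(F\Phi)\simeq\big\{\cL F+\mu\alpha\,\xi_0\xi_1F
+(\psi_0\psi_1^{-1}-1)F(\w^{0,1})\big\}\Phi.\label{Lphi}
\end{gather}
\end{lem}

\begin{proof}
All the errors have the form $F'\Phi X$, where $F'\in\cK$ is odd and $X$ is
either even in each variable or a multiple of $\sum_{x=0}^{M-1}\xi_x\xi_{x+1}$.
In both cases \eqref{orth} applies and gives
$\|F'\Phi X\|_p\lesssim\|X\|_{L^4(\nu)}$. We have
\[
(\tau_1F)\Phi\equiv e^{-ip}F\,\tau_{-1}\Phi
=\psi_0F\Phi\exp\Big(\frac{\mu\alpha}M\sum_{x=0}^{M-1}\te_x\Big).
\]
The last factor is $1+O(\gamma|p|M^{-1/2})$ in $L^4$. This proves the first
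relation in \eqref{sh}. The second is the first applied to
$\psi_0^{-1}\tau_{-1}F$.

Since $\cA e_x=\xi_x\xi_{x+1}-\xi_{x-1}\xi_x$, summation by parts gives
\[
\cA\Phi=\mu\alpha\Big(\xi_0\xi_1-\frac1M\sum_{x=0}^{M-1}\xi_x\xi_{x+1}\Big)\Phi,
\]
and the average on the right is $O(M^{-1/2})$ in $L^4$. Finally,
\[
\cS(F\Phi)=(\cS F)\Phi+\sum_{b=0}^{M-1}F(\w^{b,b+1})\nabla_b\Phi .
\]
The exchange at $b=0$ multiplies $\Phi$ by
$\psi_0\psi_1^{-1}(1+O(\gamma|p|/M))$. The exchange at $1\le b<M$ multiplies it
by $\exp(\mu\alpha(e_b-e_{b+1})/M)$. We have $F(\w^{b,b+1})=F$ for all but a
bounded number of $b$. The linear terms of these exponentials telescope, and
their remainders add up to $O(\gamma^2p^2/M)$. So the bonds $b\ge1$ contribute
$O(\gamma|p|/M)$.
\end{proof}

\subsection{Proof of \eqref{v1} and \eqref{v2}}

Take $F=\w_0$ in \eqref{Lphi}. The expression in braces is
\[
\xi_1-\xi_{-1}+\mu\alpha\,\w_0\xi_0\xi_1+\w_{-1}+\psi_0\psi_1^{-1}\w_1-2\w_0 .
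\]
By \eqref{sh}, we obtain $\cL(\w_0\Phi)\simeq\Lambda^-\Phi$. Define
\[
U=(\w_0-\mu\gamma G^-)\Phi .
\]
By \eqref{orth}, $\|U-\w_0\|_p\lesssim\gamma|p|\sqrt M$. By \eqref{Lphi},
$\|\cL(G^-\Phi)-(\cL G^-)\Phi\|_p\lesssim|p|$. Choose a bounded $k$ such that
all the terms of $\tau_{-k}Z^-$, with their bonds, lie on sites $x\le0$. By
\eqref{sh}, $\|(Z^--\tau_{-k}Z^-)\Phi\|_p\lesssim|p|$. Since
$\Theta_v=2\rho\mu-\mu^2$, Lemma \ref{lem:end} now gives
\[
\big\|\cL U+\Theta_vU-\mu\gamma(\tau_{-k}Z^-)\Phi\big\|_p
\lesssim\gamma|p|M^{-1/2}+|p|^3 .
\]
Lemma \ref{lem:flow} with $B=\Phi$, together with \eqref{basic}, yields
\[
\|\cL U+\Theta_vU\|_*\lesssim\gamma|p|\sqrt{\log M}+p^2 .
\]
Given $t$, put $\theta=\min\{t,p^{-2}\}$ and choose
$M=\lfloor\theta\rfloor+2$. Then $\lambda\theta\le1$, and Lemma \ref{lem:eig}
gives \eqref{v1}.

On the ring, $[\w_0]$ is an eigenfunction of $-\cS$ with eigenvalue
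$2-2\cos p_N$. Thus $\chi\,\cD(v)\ge(2-2\cos p_N)|([\w_0],v)|^2$. Combining
this with \eqref{diss} and Fatou's lemma proves \eqref{v2}. \qed

\section{Proof of the estimates for the energy field}\label{sec:en}

\subsection{Strategy}

In this section
\begin{equation}\label{range}
\re\mu\ge m/2>0,\qquad|p|\le m^2,\qquad\lambda=m^{7/2},
\end{equation}
and $m$ is small. For odd $F,G\in\cK$ define the \emph{string}
\[
\Q(F,G)=\sum_{r\ge1}F\,\Psi_r\,\tau_rG,\qquad\Psi_r=\prod_{0<x<r}\psi_x .
\]
For each fixed $k$ we have $\|\psi_0\|_{L^k}\le1-cm$, under $\nu$ and under the
nearby Gibbs measures. So $\Q(F,G)$ is regular, and its Gibbs averages can be
computed term by term. Put
\[
Q=\Q(\w_0,\w_0),\qquad\zeta=\langle\psi_0\rangle=1-\mu+O(m^2),\qquad
D=2\mu\big((1-\zeta)Q-\w_0\w_1\big).
\]
When $\alpha=0$, $Q$ is a quadratic field with an exponential kernel, of the
kind that solves the Poisson equation of \cite{BGJ}. In general the distance
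between its two points is measured with the lengths $\ell_x$.

Let $\cB$ be the class of bounded sums of bounded translates of strings, and let
\[
\cR=m\cB+\cK .
\]
The main step is the following proposition.

\begin{prop}\label{prop:pair}
Under \eqref{range} there is $\hat q\in Q+\frac12\w_0^2+m\cB+m\cK$ such that
\[
\big\|\cL\hat q-D+ip\,(2\rho Q+\sigma^{-2}\te_0)\big\|_*^2
\lesssim m\big(\gamma^2\log(1/m)+m^{1/2}\big).
\]
\end{prop}

In its proof, many error terms are only known to belong to a small multiple of
$\cR$. We do not compute them. The invariance of the Gibbs measures forces
their sum to be flat, and flat elements of $\cR$ can be estimated.

\subsection{Calculus of strings}

Changing the summation index gives
\begin{equation}\label{shift}
\begin{aligned}
\Q(\tau_1F,G)&=\tau_1\{\Q(\psi_0F,G)+FG\},\\
\Q(\tau_{-1}F,G)&=\tau_{-1}\{\Q(\psi_1^{-1}F,G)-\psi_1^{-1}F\,\tau_1G\},\\
\Q(F,\tau_{-1}G)&=\Q(F,\psi_0G)+FG,\\
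\Q(F,\tau_1G)&=\Q(F,\psi_{-1}^{-1}G)-\psi_0^{-1}F\,\tau_1G .
\end{aligned}
\end{equation}
Since $\psi_x^{\pm1}\in1+m\cK$, it follows that
\begin{equation}\label{R1}
\Q(\tau_1F,G)-\tau_1\Q(F,G)\in\cR,\qquad\Q(F,\tau_1G)-\Q(F,G)\in\cR .
\end{equation}
We also have
\begin{equation}\label{R2}
\cL\Q(F,G)-\Q(\cL F,G)-\Q(F,\cL G)\in\cR .
\end{equation}
Indeed,
\begin{equation}\label{APsi}
\cA\Psi_r=\mu\alpha(\xi_0\xi_1-\xi_{r-1}\xi_r)\Psi_r .
\end{equation}
The only exchanges that change $\Psi_r$ are those at $b=0$ and $b=r-1$. They
multiply it by $\psi_0\psi_1^{-1}$ and by $\psi_r\psi_{r-1}^{-1}$. Except for a
bounded number of values of $r$, which contribute an element of $\cK$, no bond
touches both ends. This proves \eqref{R2}.

Call $\Q(F,G)$ \emph{separated} if $F$ depends on sites $x\le0$ and $G$ on
sites $x\ge0$. By iterating the first and third identities in \eqref{shift},
any string is a translate of a separated string plus an element of $\cK$. For a
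separated string,
\begin{equation}\label{avg}
\overline{\Q(F,G)}=\frac{\overline F\;\overline G}{1-\overline{\psi_0}} .
\end{equation}
Moreover $\Q(F,G)=FB$ with $B=\sum_r\Psi_r\tau_rG$. The parity sets of the
$r$-th term of $B$ are nonempty and lie within a bounded distance of $r$. So
distant terms are orthogonal, and
$\|B\|^2\lesssim\sum_r\|\Psi_r\|^2\lesssim1/m$. By \eqref{orth},
\begin{equation}\label{Bnorm}
\|X\|_p\lesssim m^{-1/2}\qquad\text{for all }X\in\cB .
\end{equation}
Lemma \ref{lem:flow} applies to $FB$, by taking partial sums. Its mirror image
applies at the other end, because
$\Q(F,G)\equiv G\sum_re^{-ipr}\tau_{-r}(F\Psi_r)$. Thus, for a separated string,
\begin{equation}\label{ends}
\|\Q(F,G)\|_*^2\lesssim\frac1m\times
\begin{cases}
1&\text{if one end is of the form }\nabla_bH,\\
\lambda^{-1/2}&\text{if one end has degree at least }2,\\
\log(1/m)&\text{if one end has degree at least }3.
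\end{cases}
\end{equation}
In the first case it is understood that the bond and $H$ lie in the half-line
of that end. In all three cases the string is flat, by \eqref{avg}.

\begin{lem}\label{lem:R}
If $R\in\cR$ is flat, there is $G\in\cK$ with $\|R-\cL G\|_*^2\lesssim1/m$.
\end{lem}

\begin{proof}
Call a function \emph{harmless} if it is flat and its squared $*$-seminorm is
$O(1/m)$. We claim that every element of $\cR$ is the sum of an element of $\cK$
and a harmless function. It suffices to treat $m\Q(F,G)$, where the string is
separated and $F,G$ are products.

If one end has degree at least $2$, this term is harmless by \eqref{ends},
since $m\lambda^{-1/2}=m^{-3/4}$. Otherwise each end is a single odd factor. By
the first case of \eqref{ends} we may move both factors to site $0$, and we are
left with $m\Q(\phi_0,\varphi_0)$. The third identity in \eqref{shift} gives
$\Q(\phi_0,\varphi_0)=\phi_0\varphi_1+\Q(\phi_0,\psi_0\varphi_1)$. Since
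$\psi_0\varphi_1=\varphi_0\psi_1+\nabla_0(\varphi_0\psi_1)$,
\[
(1-\zeta)\Q(\phi_0,\varphi_0)=\phi_0\varphi_1
+\Q\big(\phi_0,\varphi_0(\psi_1-\zeta)\big)
+\Q\big(\phi_0,\nabla_0(\varphi_0\psi_1)\big).
\]
The function $\varphi_0(\psi_1-\zeta)$ lies in $m\cK$ and has degree $2$. So the
last two terms are harmless by \eqref{ends}. As $m/(1-\zeta)$ is bounded, the
claim follows.

If $R$ is flat, then so is the element of $\cK$ given by the claim. By Lemma
\ref{lem:local} it equals $\cL G+Z$ with $Z$ residual, and
$\|Z\|_*^2\lesssim\log(1/m)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pair}}

Let $q=Q+\frac12\w_0^2$. Appendix \ref{app:gen} proves the identity
\begin{equation}\label{Lq}
\cL q=(\tau_1-1)J_0+\Q(\Lambda^-,\w_0)+\Q(\w_0,\Lambda^+)
-2\mu\,\w_0\w_1+m\delta\,\cK,
\end{equation}
where
\begin{equation}\label{J}
J_0=\Q(\psi_0\xi_0+\psi_{-1}\w_0,\w_0)
+\tau_{-1}\Q\big(\psi_1^{-1}(\xi_0-\w_0),\w_0\big)+I .
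\end{equation}
Here $I\in\cK$ is invariant under $\w\mapsto-\w$, and
$\overline I=\beta^{-1}$ at zero tension.

\smallskip
\emph{Step 1: correcting the ends.} Put
\[
q_1=q-\mu\gamma\big\{\Q(G^-,\w_0)+\Q(\w_0,G^+)\big\}.
\]
We have $\cL\w_0=(\tau_1-1)w$ with $w=\xi_0+\xi_{-1}+\w_0-\w_{-1}$, which is
odd. By \eqref{R1} and \eqref{R2},
\begin{align*}
\cL\Q(G^-,\w_0)&=\Q(\cL G^-,\w_0)+\cR,\\
\cL\Q(\w_0,G^+)&=\Q(\w_0,\cL G^+)+(\tau_1-1)\Q(w,G^+)+\cR .
\end{align*}
Choose a bounded $k$ such that all the terms of $\tau_{-k}Z^-$, with their
bonds, lie on sites $x\le0$, and those of $\tau_kZ^+$ on sites $x\ge0$. Set
\[
E=\tau_k\Q(\tau_{-k}Z^-,\w_0)+\Q(\w_0,\tau_kZ^+).
\]
By \eqref{R1}, $E$ differs from $\Q(Z^-,\w_0)+\Q(\w_0,Z^+)$ by an element of
$\cR$. By \eqref{ends}, $E$ is flat and $\|E\|_*^2\lesssim m^{-1}\log(1/m)$.

Insert Lemma \ref{lem:end} in \eqref{Lq}. The terms $\pm2\rho\mu Q$ cancel, and
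$2\mu^2Q-2\mu\w_0\w_1\in D+m^3\cB$. We arrive at the identity
\begin{equation}\label{Lq1}
\cL q_1=(\tau_1-1)J+D+\mu\gamma E+m\delta R,\qquad
J\in J_0+m\cB,\quad R\in\cR .
\end{equation}

\smallskip
\emph{Step 2: the remainder is flat.} By \eqref{avg},
\[
\overline D=2\mu\,\sv^2\Big(\frac{1-\zeta}{1-\overline{\psi_0}}-1\Big)=O_3 .
\]
Take Gibbs averages in \eqref{Lq1} and use \eqref{zero}. Since $D$ and $E$ are
flat, $R$ is flat. Lemma \ref{lem:R} provides $G_1\in\cK$ with
\[
\|m\delta(R-\cL G_1)\|_*^2\lesssim m\delta^2\lesssim m(\gamma^2+m^2).
\]

\smallskip
\emph{Step 3: the transport term.} By \eqref{basic}, \eqref{J} and
\eqref{Bnorm},
\[
(\tau_1-1)J\equiv-ip\big\{2\rho Q+2\Q(\xi_0-\rho\w_0,\w_0)+I\big\}+X,\qquad
\|X\|_p\lesssim m^{5/2}.
\]
Thus $\|X\|_*^2\lesssim m^5/\lambda=m^{3/2}$.

The term $-2ip\,\Q(\xi_0-\rho\w_0,\w_0)$ belongs to $m\gamma\cR$. It is flat by
\eqref{alpha} and \eqref{avg}. By Lemma \ref{lem:R} it equals
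$m\gamma\cL G_2$, with $G_2\in\cK$, up to a term of squared $*$-seminorm
$O(m\gamma^2)$.

The function $\overline I$ is even in $\sv$ and equals $\beta^{-1}$ at $\sv=0$.
On that line $\partial_\beta\se=-\sigma^2$ at $\beta=1$. So Lemma
\ref{lem:local} gives
\[
I=1+\sigma^{-2}\te_0+a_3\w_0\w_1+a_5\te_0\te_1+\cL G_3+Z .
\]
By Lemma \ref{lem:flow},
\[
\|p(I-\sigma^{-2}\te_0-\cL G_3)\|_*^2\lesssim m^4\lambda^{-1/2}=m^{9/4}.
\]

The proposition follows from \eqref{Lq1} and these bounds, with
\[
\hat q=q_1-m\delta G_1-m\gamma G_2+ipG_3 . \qed
\]

\subsection{Proof of \eqref{e1} and \eqref{e2}}

Let $\mu$ be the root of $\mu^2=i\rho p$ with positive real part. Then
\eqref{range} holds, $m^2=\rho|p|$, and $\Theta_e(p)=-\mu^3/(2\sigma^2)$.
Moreover $D-2i\rho pQ\in-2\mu\w_0\w_1+m^3\cB$. Proposition \ref{prop:pair} and
\eqref{Bnorm} therefore give
\begin{equation}\label{fin}
\big\|\cL\hat q+2\mu\,\w_0\w_1+ip\sigma^{-2}\te_0\big\|_*^2
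\lesssim m\big(\gamma^2\log(1/m)+m^{1/2}\big).
\end{equation}
On the other hand,
\[
\cL\te_0\equiv(1-e^{ip})\xi_0\xi_1-(2-2\cos p)\te_0 .
\]
By \eqref{alpha}, $\xi_0\xi_1-\rho^2\w_0\w_1$ is flat, so it equals $\cL G+Z$
with $G\in\cK$ and $Z$ residual. Hence
\begin{equation}\label{fin2}
\big\|\cL(\te_0+ipG)+ip\rho^2\w_0\w_1\big\|_*^2
\lesssim p^2\log(1/m)+p^4/\lambda\lesssim m^{7/2}.
\end{equation}
Define
\[
U=\te_0+ipG-\tfrac12\rho\mu\,\hat q .
\]
By \eqref{Bnorm}, $\|U-\te_0\|_p\lesssim m^{1/2}$, and so
$\|\Theta_e(U-\te_0)\|_*^2\lesssim m^7/\lambda=m^{7/2}$. When \eqref{fin} and
\eqref{fin2} are combined, the coefficient of $\w_0\w_1$ in $\cL U$ is
$-ip\rho^2+\rho\mu^2=0$. That of $\te_0$ is
$i\rho p\mu/(2\sigma^2)=-\Theta_e$. Consequently
\[
\|\cL U+\Theta_eU\|_*^2\lesssim|p|^{3/2}\big(\gamma^2l_p+|p|^{1/4}\big).
\]
Apply Lemma \ref{lem:eig}. Here $\epsilon$, $\re\Theta_e$ and $\lambda$ are of
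order $|p|^{1/4}$, $|p|^{3/2}$ and $|p|^{7/4}$ respectively. We obtain
\eqref{e1} and \eqref{e2}, which completes the proof of Theorem \ref{th:mode}.
\qed

\subsection{Proof of Theorem \ref{th:gk}}

Take $p=p_N=0$. On the ring let $u=(z-\cL^*)^{-1}[j_0]$ and
\[
\kappa_N=([j_0],u)=z\|u\|^2+\cD(u).
\]
By Appendix \ref{app:ring} and dominated convergence, $\kappa_N\to\kappa(z)$.
The current $j_0$ has degree $2$. So \eqref{dual} and Lemma \ref{lem:flow},
with $\lambda=z$, give $\kappa(z)\lesssim\|j_0\|_*^2\lesssim z^{-1/2}$.

For the lower bound put $\Gamma=1+\gamma^2\log(1/z)$ and
$\mu=m=\sqrt{z/\Gamma}$. Then $\lambda=m^{7/2}\le z$. The function $D$ is flat
and belongs to $m\cR$. Proposition \ref{prop:pair} and Lemma \ref{lem:R} thus
provide $F\in q+m\cB+m\cK$ with
\[
\|F\|_0^2\lesssim1/m,\qquad\|\cL F\|_*^2\lesssim m\Gamma ,
\]
where $\|\cdot\|_0$ is the seminorm $\|\cdot\|_p$ at $p=0$.

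The only parity set of $j_x$ is $\{x,x+1\}$. Hence
$\sum_x\langle q\,j_x\rangle=-\langle\w_0\xi_0\rangle^2=-1$. For the same
reason, only a bounded number of terms of a string are correlated with the
currents. Therefore $\sum_x\langle Fj_x\rangle=-1+O(m)$.

For a partial sum $F'$ of $F$ we have $([F'],[j_0])=([(z-\cL)F'],u)$. Use
\eqref{dual}, let $N\to\infty$, and then let $F'\to F$. For $z$ small this gives
\[
1\lesssim\kappa(z)\big(z\|F\|_0^2+\|\cL F\|_*^2\big)
\lesssim\kappa(z)\Big(\frac zm+m\Gamma\Big)=2\kappa(z)\sqrt{z\Gamma}. \qed
\]

\appendix

\section{Periodic approximation}\label{app:ring}

Let $\w^K$ be the dynamics on the ring $\{-K,\dots,K\}$. It is globally defined
because the energy is conserved. Construct all these processes from the same
initial configuration, of law $\nu$, and the same Poisson clocks. Fix $T$, and
let $F$ be $\w_0$, $\te_0$ or $j_0$. We claim that, for every $k$,
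\begin{equation}\label{cauchy}
\sup_{K'\ge K}\ \sup_{t\le T}\ \E\,|F(\w^K(t))-F(\w^{K'}(t))|^2\le C(k,T)K^{-k}.
\end{equation}

By stationarity, the total variation of $\exp(a\,\w_x(t))$ on $[0,T]$ has an
expectation bounded uniformly in $x$ and in the ring, for every $a\in\R$. So,
outside an event of probability smaller than any power of $K^{-1}$, both
processes are bounded by $\log K$ on $[-K,K]\times[0,T]$. Let $d_r(t)$ be the
expectation of $\sum_{|x|\le r}|\w^K_x(t)-\w^{K'}_x(t)|$ on the event that this
bound holds up to time $t$. On $[-\log K,\log K]$ the Lipschitz constant of
$\xi$ is at most a power of $\log K$. An exchange brings in at most the
discrepancy of a neighboring site. Hence, for $K$ large,
\[
d_r(t)\le(\log K)^C\int_0^td_{r+1}(s)\,ds\quad(r<K),\qquad d_K\le6K\log K .
\]
By iteration, $d_r$ decays faster than any power of $K$ for each fixed $r$.
H\"older's inequality and stationarity then give \eqref{cauchy}.

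The same argument, applied to any fixed site, shows that the periodic processes
converge. Their limit is the infinite dynamics. The comparison applies equally
to any stationary solution of the infinite system, so this is the process
considered in \cite{BGJS}.

Finally, $F(\w^K(t))$ is independent of the initial data outside $[-K,K]$.
Taking $K$ close to $|x|/2$ in \eqref{cauchy} shows that the correlations at
distance $|x|$ decay faster than any power, uniformly in the size of the ring.
The series defining $C^v$, $C^e$ and the current correlation therefore converge
absolutely. They are the limits of their periodic versions, uniformly in $p$
and in $t\le T$.

\section{Proof of the identity \eqref{Lq}}\label{app:gen}

From \eqref{APsi},
\[
\cA Q=\Q(\xi_1-\xi_{-1}+\mu\alpha\,\w_0\xi_0\xi_1,\ \w_0)
+\Q(\w_0,\ \xi_1-\xi_{-1}-\mu\alpha\,\w_0\xi_0\xi_{-1}).
\]
The term $\w_0\Psi_r\w_r$ is changed only by the exchanges at $b=-1,0,r-1,r$.
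For $r=1$ the exchange at $b=0$ has no effect. Summing over $r$ gives
\[
\cS Q=\Q(\w_{-1},\w_0)+\tau_1\Q(\psi_{-1}\w_0,\w_0)
+\Q(\w_0,\psi_1\w_0)+\Q(\w_0,\w_1)-4Q+2\w_0\w_1 .
\]
In addition,
\[
\cL(\tfrac12\w_0^2)=\w_0\xi_1-\tau_{-1}(\xi_0\w_1)
+\tfrac12(\tau_1-1)(\w_0^2-\w_{-1}^2).
\]
Apply \eqref{shift} to the strings with an end $\xi_{\pm1}$ or $\w_{\pm1}$, and
add the three formulas. The result is
\begin{align*}
\cL q={}&\tau_1\Q(\psi_0\xi_0+\psi_{-1}\w_0,\w_0)
-\tau_{-1}\Q\big(\psi_1^{-1}(\xi_0-\w_0),\w_0\big)\\
&+\Q(\mu\alpha\,\w_0\xi_0\xi_1-2\w_0,\ \w_0)+\Q(\w_0,\Lambda^+)\\
&+(\tau_1-1)\big\{\w_0\xi_0+\tfrac12(\w_0^2-\w_{-1}^2)\big\}+\tau_{-1}Y^-+Y^+,
\end{align*}
where
\[
Y^-=\big((\psi_1^{-1}-1)\xi_0-\psi_1^{-1}\w_0\big)\w_1,\qquad
Y^+=\w_0\big((1-\psi_0^{-1})\xi_1+(2-\psi_0^{-1})\w_1\big).
\]
Write $\tau_1=1+(\tau_1-1)$ and $\tau_{-1}=1-(\tau_1-1)\tau_{-1}$. We get
\[
\cL q=(\tau_1-1)J_0+\Q(\Lambda^-,\w_0)+\Q(\w_0,\Lambda^+)+Y^-+Y^+,
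\]
with $J_0$ as in \eqref{J} and
\[
I=\w_0\xi_0+\tfrac12(\w_0^2-\w_{-1}^2)-\tau_{-1}Y^- .
\]
The function $I$ is invariant under $\w\mapsto-\w$. Since $Y^-$ is odd in
$\w_0$, \eqref{ibp} gives $\overline I=\beta^{-1}$ at zero tension. Finally
$\psi_x^{-1}\in1+\mu+m\delta\cK$ and $\xi_x\in\w_x+\gamma\cK$. Hence
$Y^-+Y^+\in-2\mu\,\w_0\w_1+m\delta\cK$, which proves \eqref{Lq}.

\end{document}
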